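# Finite type invariants do not separate integral homology 3–spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct arbitrarily large finite families of pairwise non-homeomorphic irreducible integral homology 3–spheres with the same Le–Murakami–Ohtsuki invariant. This disproves the conjecture that this invariant is complete. Hence rational finite type invariants separate neither integral homology 3–spheres nor, with respect to null Lagrangian-preserving surgeries, pairs made of such a manifold and a knot. The main step shows that a connected trivalent graph vanishes modulo AS and IHX once it contains enough disjoint symmetrized subdiagrams with an odd number of legs.

## 1 Introduction

Ohtsuki [Oht96] carried the theory of finite type invariants from knots to integral homology 3–spheres ($\mathbb Z$–spheres). Le, Murakami and Ohtsuki [LMO98] then derived from the Kontsevich integral an invariant $Z^{LMO}$ with values in a space of trivalent graphs. Le [Le97] proved that it determines all rational finite type invariants of $\mathbb Z$–spheres. For knots in homology spheres, there are parallel theories, due to Garoufalidis and Rozansky [GR04] for the null-move and to Moussard [Mou17] for null Lagrangian-preserving (LP) surgeries. The search for a universal invariant, which is the subject of [Mou17], was completed by Audoux and Moussard [AM23].

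Once a universal invariant is known, the problem is to understand how much it sees.

**Question 1.** Does $Z^{LMO}$ separate $\mathbb Z$–spheres?

A positive answer is Conjecture 11.2 in Ohtsuki's problem list [Oht02], and Lescop raises the question again in [Les20, §1.6]. Bar-Natan and Lawrence [BL04] showed that $Z^{LMO}$ does not separate lens spaces, but does separate Seifert fibered $\mathbb Z$–spheres. We show that the answer to Question 1 is negative.

Our examples differ by the orientations of some companion knots. The idea of reversing pieces of a JSJ decomposition is due to Kuperberg [Kup96], who used it to show that Vassiliev invariants cannot separate unoriented knots unless they detect orientation. Reversing a knot changes the sign of the diagrams with an odd number of legs in its Kontsevich integral. Counterexamples would thus follow from a positive answer to the next question.

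**Question 2.** Do all connected diagrams with an odd number of unordered legs vanish?

Such diagrams are invisible to simple Lie algebras, and they vanish up to four loops [Kup26]. We leave Question 2 open. We prove instead that these diagrams are uniformly nilpotent inside connected closed graphs, and that this suffices. There are three steps.

- We present Vogel's algebra $\Lambda$, which is isomorphic to the space of connected closed graphs, as a quotient of an explicit ring of polynomials. The graphs we care about are then supported on the exceptional line of Vogel's plane.
- We exclude the points of this line with non-negative parameters.
- At the other points, we prove the nilpotence by studying Lie algebras in tensor categories.

We build on the work of Vogel [Vog11] and Kneissler [Kne01]. Two statements that we need and prove, the surjectivity in Proposition 2.6 and the finiteness in Lemma 3.4, correspond to conjectures recorded in [Kne01] and [Mar18]. The last step uses Deligne's method of adjoining vectors to a tensor category [Del02], the dimension formula of Landsberg and Manivel [LM02], and extremal elements [ZK90, CSUW01]. It ends with an argument modelled on the theory of root-graded Lie algebras [BM92].

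Our examples are toroidal, and we do not make their size explicit. We do not decide whether $Z^{LMO}$ detects $S^3$.

**Notations.** A *diagram* is a uni-trivalent graph with oriented trivalent vertices, considered over $\mathbb Q$ modulo AS and IHX. Its univalent vertices are its *legs*. A *strut* is a diagram reduced to one edge. A $\mathbb Z$SK–pair $(M,K)$ consists of a $\mathbb Z$–sphere $M$ and a knot $K\subset M$.

**Plan of the paper.** Section 2 states the results and deduces the examples from the vanishing theorem. Section 3 gives generators for spaces of connected diagrams. Sections 4, 5 and 6 carry out the three steps above. Section 7 proves the vanishing theorem.

## 2 Statement of the results

### 2.1 Finite type invariants

**Theorem 2.1.** *For every $n$, there are pairwise non-homeomorphic irreducible $\mathbb Z$–spheres $M_0,\dots,M_n$, each obtained by $+1$ surgery on a knot in $S^3$, such that*
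$$Z^{LMO}(M_0)=\dots=Z^{LMO}(M_n).$$

**Corollary 2.2.** *All rational finite type invariants agree on the $M_i$. For any $\mathbb Z$SK–pair $(M,K)$, the pairs $(M\sharp M_i,K)$ are pairwise non-homeomorphic and have the same rational finite type invariants with respect to null LP–surgeries.*

*Proof.* The first assertion follows from [Le97]. If $\lambda$ is a finite type invariant of pairs, then $M'\mapsto\lambda(M\sharp M',K)$ is of finite type for Borromean surgeries, hence in Ohtsuki's sense [GGP01]. The pairs are distinct by uniqueness of prime decompositions. ∎

### 2.2 Odd diagrams

An *odd diagram* is a connected diagram with an odd number of legs, averaged over all permutations of its legs. A combination of diagrams *contains $N$ odd diagrams* if it is obtained by gluing a diagram to the legs of a disjoint union of $N$ odd diagrams.

**Lemma 2.3.** *Odd diagrams evaluate to zero in complex simple Lie algebras and in basic classical Lie superalgebras.*

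*Proof.* The value is an invariant polynomial of odd degree. The Chevalley automorphism preserves it and acts by $-1$ on a Cartan subalgebra $\mathfrak h$, so it vanishes on $\mathfrak h$. Since $\mathfrak g=\mathfrak h+[\mathfrak g,x]$ for generic $x\in\mathfrak h$, it is zero. ∎

In Section 7, we prove:

**Theorem 2.4.** *There is an integer $N$ such that every connected closed diagram containing $N$ odd diagrams is zero.*

*Proof of Theorem 2.1.* Take $N\ge3$ as in Theorem 2.4, and $n\geq1$. For $0\le i\le N$, let $K_i$ be the oriented pretzel knot $(3,5,7+2i)$. These knots are hyperbolic, have distinct determinants and non-zero signature, and are non-invertible [Tro63]. Write $-K$ for the reverse of $K$. For $\varepsilon\in\{\pm1\}^N$, set
$$K_\varepsilon=K_0\,\sharp\,\varepsilon_1K_1\,\sharp\cdots\sharp\,\varepsilon_NK_N,$$
and let $C_\varepsilon$ be the $(2,1)$–cable of $K_\varepsilon$. Let $C_\pm$ be the connected sum of the $C_\varepsilon$ with $\varepsilon_1\cdots\varepsilon_N=\pm1$. Define $M_i$ by $+1$ surgery on the connected sum of $i$ copies of $C_+$ and $n-i$ copies of $C_-$.

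Let $Z$ be the Kontsevich integral, normalized to be multiplicative. Then
$$\sum_\varepsilon\varepsilon_1\cdots\varepsilon_N\,Z(K_\varepsilon)=Z(K_0)\prod_{i=1}^N\big(Z(K_i)-Z(-K_i)\big).$$
Under the Poincaré–Birkhoff–Witt isomorphism, each difference on the right is a series of diagrams with an odd number of legs. Each of those has an odd component. So the sum is a series of terms containing $N$ odd diagrams.

Let $\Upsilon$ be the wheeling isomorphism [BLT03], and let $z(K)$ be the connected part of $\Upsilon^{-1}Z(K)$. Then $z$ is additive under connected sum and $\Upsilon^{-1}Z=\exp_\sqcup z$. Cabling and $\Upsilon^{-1}$ act linearly, by operations on the circle and on the legs attached to it, so they leave the odd diagrams intact. Hence $z(C_+)-z(C_-)$ is a series of *connected* diagrams containing $N$ odd diagrams.

The LMO invariant of a $+1$ surgery is also a linear function of $Z$, defined by operations on the circle [LMO98]. Thus every term of $Z^{LMO}(M_i)-Z^{LMO}(M_0)$ has a component containing $N$ odd diagrams. It vanishes by Theorem 2.4.

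It remains to distinguish the $M_i$. The exterior of a composite knot contains a composing space, fibered by meridians. Integral surgery fills it without creating a singular fiber. So $M_i$ is irreducible, and its JSJ tree has a central vertex with $n2^{N-1}$ branches. Each branch consists of a cable space followed by the exterior of some $K_\varepsilon$. A homeomorphism preserves the center of the tree, hence matches these exteriors.

By [GL89] and unique factorization of knots, the exterior of $K_\varepsilon$ determines $\varepsilon$: the signatures exclude a mirror image, and $K_0$ excludes a global reversal. The number of branches with $\varepsilon_1\cdots\varepsilon_N=1$ is $i2^{N-1}$, so it determines $i$. ∎

### 2.3 Vogel's algebra

Let $F_k$ be the space of connected diagrams with $k$ numbered legs. Let $\Lambda\subset F_3$ be the alternating part. By [Vog11], $\Lambda$ is a commutative algebra, graded by the number of loops, which acts on connected diagrams by insertion at any trivalent vertex. Moreover:

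- $F_1=0$;
- $F_2$ is the sum of the line spanned by the strut and of a free $\Lambda$–module generated by the bubble;
- $F_0$ is freely generated by the closure $\theta$ of the bubble.

For $\Gamma\in F_0$, define $[\Gamma]\in\Lambda$ by $\Gamma=[\Gamma]\theta$. Inserting a bubble is multiplication by $2t$, where $t\in\Lambda$ is the triangle.

We use four operations on legs. The operator $P_{ij}$ exchanges the legs $i$ and $j$. The operator $Y_{ij}:F_{k-1}\to F_k$ forks one leg into two legs $i,j$. The operator $B_{ij}:F_k\to F_{k-1}$ joins the legs $i,j$ at a vertex carrying a new leg. Finally, $\Psi_{ij}$ adds an edge between the legs $i$ and $j$. Its sign is such that, in a Lie algebra with $\mathfrak g\otimes\mathfrak g$ identified with $\operatorname{End}\mathfrak g$, we have $\Psi(x\otimes y)=\operatorname{ad}x\operatorname{ad}y$. The IHX relation gives
$$\Psi_{ij}(1-P_{ij})=\pm Y_{ij}B_{ij},\qquad B_{ij}Y_{ij}=\pm2t,\qquad \Psi_{ij}Y_{ij}=tY_{ij},\tag{1}$$
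$$[\Psi_{ij},\Psi_{il}+\Psi_{jl}]=0,\qquad \sum_{j\ne i}\Psi_{ij}=2t.\tag{2}$$
For a set $A$ of legs, let $H_A$ be the sum of the $\Psi_{ij}$ over the pairs in $A$. If $A'$ is the complement of $A$, then (2) gives
$$H_A-H_{A'}=t\,(|A|-|A'|).\tag{3}$$

We view diagrams with four legs as operators on two strands, and denote their closure by $\operatorname{tr}$. Let $U$ be the pair of struts that joins the two inputs and joins the two outputs. Define the *ladders* $L_n=\Psi^n(1+P)/2$.

Let $R=\mathbb Q[t,\sigma_2,\sigma_3]$ be the ring of symmetric polynomials in $\alpha,\beta,\gamma$, where
$$c(u)=(u-\alpha)(u-\beta)(u-\gamma)=u^3-tu^2+\sigma_2u-\sigma_3.$$
Set $\omega=-c(-t)=2t^3+t\sigma_2+\sigma_3$ and $R_0=\mathbb Q[t]\oplus\omega R$. Define an $R$–linear map $\mu:uR[u]\to R$ by
$$\mu(u)=-\tfrac12,\qquad\mu(u^2)=\tfrac32t,\qquad\mu(u^3)=\tfrac12t^2,\qquad\mu(ugc)=-\sigma_3\,g(2t)\quad\text{for }g\in R[u].\tag{4}$$

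**Theorem 2.5** ([Vog11, Kne01]).

1. *The $\mu(u^n)$, $n\ge2$, generate $R_0$. There is a graded algebra morphism $\varphi:R_0\to\Lambda$ with $\varphi(\mu(u^n))=[\operatorname{tr}L_n]$.*
2. *In the Lie superalgebras below, $\varphi(r)$ evaluates to $r(\alpha,\beta,\gamma)$ times the bracket. The parameters are $(-2,2,n)$ for $\mathfrak{sl}_n$ and $(-2,4,n-4)$ for $\mathfrak{so}_n$. They are any point with $\omega=0$, $t=2$ for $\mathfrak{sl}_2$, and a general point with $t=0$ for the family $D(2,1;\cdot)$. For $A_1,A_2,G_2,D_4,F_4,E_6,E_7,E_8$, they are $(-2,\beta,2\beta-4)$ with $\beta=\frac83,3,\frac{10}3,4,5,6,8,12$.*
3. *Some non-zero element of $\Lambda$ of degree $15$ is killed by $t$.*

In these references, the generators are $x_n=\mu(u^{n+1})+t^n/2$, and (4) is their recursion. For the first point, Kneissler's Theorem 1 gives relations between the $x_n$ in $\Lambda$, and the proof of his Theorem 2 shows that these relations present $R_0$. The last point is in [Vog11, §8]; see also [PM12].

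Set
$$\rho=c(2t/3),\qquad Q=t\,\omega\prod(\alpha+\beta)\prod(2\alpha+\beta),$$
where the products run over the three unordered and the six ordered pairs of variables. In Section 4, we prove:

**Proposition 2.6.** *The map $\varphi$ is onto. Its kernel $I$ is an ideal of $R$, and $\rho QR\subset I\subset QR$.*

Write $I=QJ$. The equation $\rho=0$ defines the *exceptional line*. Setting $\gamma=2\alpha+2\beta$ identifies $R/\rho$ with the ring of symmetric polynomials in $\alpha,\beta$. Let $\bar J$ be the image of $J$ in this ring. In Section 5, we prove:

**Proposition 2.7.** *The ideal $\bar J$ has no zero with $\alpha\ge0$ and $\beta>0$.*

### 2.4 Exceptional algebras

Set $p=\sigma_2-2t^2/9$ and $\kappa(u)=u^2-\frac t3u+p$. Modulo $\rho$, we have $\kappa(u)=(u-\alpha)(u-\beta)$. Define
$$\mathcal K=\kappa(\Psi)L_0+\tfrac p2\,U.$$
This element is symmetric in its four legs. This is clear for $L_0+\frac12U$. As for $L_2$, permuting the legs of a square changes it by triangles, so its symmetrization is $L_2$ minus a multiple of $tL_1$. Evaluation in $\mathfrak{sl}_2$ shows that this symmetrization is $L_2-\frac t3L_1$.

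Fix $\beta_0\in\mathbb C$, either non-real or real and at least $2$. Fix $m\geq1$ and set $S=\mathbb C[\beta]/(\beta-\beta_0)^m$. Map $R/\rho$ to $S$ by $\alpha\mapsto-2$. In $S$, we have $t=3(\beta-2)$ and $p=-2\beta$, and we set
$$d=-2\kappa(2t)/p=2(3\beta-5)(5\beta-12)/\beta.$$

A *tensor category* will be a rigid, symmetric, idempotent complete $S$–linear category, not necessarily abelian. An *exceptional algebra* is a Lie algebra $\mathfrak g$ in such a category, with a non-degenerate invariant symmetric form, such that the bubble equals $2t$, the dimension is $d$, and $\mathcal K=0$. These are the relations of Deligne's exceptional series [Del96].

The *index* of $\mathfrak g$ is the least $r$ such that the tensor product of any $r$ odd diagrams evaluates to zero. In Section 6, we prove:

**Theorem 2.8.** *The universal exceptional algebra over $S$, whose morphisms are diagrams modulo these relations, has finite index.*

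## 3 Inert legs

Let $w$ be a homogeneous linear form on $F_k$. Say that the leg $i$ is *inert* for $w$ if $w$ kills every connected diagram in which $i$ and another leg are attached to equal or adjacent trivalent vertices. Let $w^{[i]}=wB_{i'i''}$ be the form on $F_{k+1}$ obtained by joining two legs $i',i''$ into the leg $i$.

A leg $i$ attached to a separating edge can be slid across one side of this edge. The diagram therefore lies in $\sum_jY_{ij}F_{k-1}$. This gives the first two of the following facts. The third follows from (2) and IHX.

- **(a)** If $wY_{ij}=0$ and $w\Psi_{ij}=0$ for all $j$, then $i$ is inert.
- **(b)** If $i$ is inert and $w^{[i]}=0$, then $w=0$.
- **(c)** If $1$ is inert for $w$, it is inert for $wY_{ij}$ and $w\Psi_{ij}$ whenever $i,j\ne1$.

**Lemma 3.1.** *Assume that $k\ge3$ and that the leg $1$ is inert for $w$.*

1. *The form $w$ is alternating.*
2. *If $1$ is also inert for $w^{[k]}$, then $w=0$.*

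*Proof.* We use induction on the number of trivalent vertices, for all $k$ at once.

We first show that all legs are inert. Let $i,j\ne1$. If $k=3$, sliding $i$ shows that $wY_{ij}=0$. If $k\ge4$, the leg $1$ is inert for $wY_{ij}$ and for $wY_{ij}B_{ij}=\pm w\Psi_{ij}(1-P_{ij})$. So $wY_{ij}=0$ by the second assertion and induction. By induction again, $w\Psi_{ij}$ is alternating. Thus
$$w\Psi_{ij}=\tfrac12w\Psi_{ij}(1-P_{ij})=\pm\tfrac12wY_{ij}B_{ij}=0,$$
and (a) applies.

Now consider a trivalent vertex with edges $a,b,c$. Let $(a,b)$ be the value of $w$ when a leg $i$ is attached to $a$ and a leg $j$ to $b$, next to this vertex. Inertness gives $(a,a)=0$. Sliding each leg across the vertex then shows that $(a,b)$ is alternating under permutations of $a,b,c$. Taking AS into account, we get:

$(*)$ *on this configuration, $w$ is antisymmetric in $i,j$ and symmetric in the three edges.*

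To prove the first assertion, we may assume that $w$ is symmetric in the legs $1,2$, and show that $w=0$. Set $g=w^{[3]}$ and $g'=g\Psi_{13'}$. The form $g'$ evaluates $w$ on the configuration $(*)$ for the legs $1,3$. So it is symmetric in the three corresponding legs $a,b,c$.

We claim that $2$ is inert for $g'$. Only its position relative to $a,b,c$ needs checking. By symmetry, it suffices to treat the leg $a$ whose edge carries $1$. If $2$ and $a$ are attached to the same vertex, then $1$ and $2$ are attached to adjacent vertices, and $w$ vanishes. If $2$ and $a$ are attached to adjacent vertices, then $1$ and $2$ are in the configuration $(*)$. There $w$ is both symmetric and antisymmetric in them, so it vanishes.

By induction $g'$ is alternating, hence zero. Likewise $g\Psi_{13''}=0$. All the other conditions in (a) follow from the inertness of $1$ for $w$, so $1$ is inert for $g$. By induction $g$ is alternating. It is also symmetric in $1,2$, so $g=0$, and $w=0$ by (b).

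For the second assertion, set $g=w^{[k]}$. Since $w$ is alternating, $1$ is inert for $w^{[2]}$ as well. It is then inert for $g^{[2]}$: use $w^{[2]}$ when $1$ is next to $2'$ or $2''$, and $w^{[k]}$ otherwise. By induction $g=0$, and $w=0$ by (b). ∎

Let $F_k^{\rm alt}$ be the alternating part of $F_k$. By (a), the lemma gives
$$F_k=F_k^{\rm alt}+\sum_j\big(Y_{1j}F_{k-1}+\Psi_{1j}F_k\big).$$
Induction on the degree yields:

**Corollary 3.2.** *For $k\ge3$, the space $F_k$ is generated under the $\Psi_{ij}$ by $F_k^{\rm alt}$ and the $Y_{ij}F_{k-1}$.*

On $F_3$, each $\Psi_{ij}$ equals $t$ by (3). Hence $F_3=\Lambda$.

**Lemma 3.3.** *The subspace of $F_4$ fixed by $P_{12}$ is $\Lambda[\Psi]L_1$, where $\Psi=\Psi_{12}$.*

*Proof.* Let $S_3$ permute the legs $1,2,3$. Let $\Pi$ be its symmetrizer, and set $\Pi'=1-\Pi$. By (3), $\Psi_{12}+\Psi_{13}+\Psi_{23}=2t$, and complementary pairs of legs give the same operator. In particular, $\Pi\Psi\Pi=\frac{2t}3\Pi$.

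Suppose that $P_{12}v=v$ and $\Pi v=0$. Let $\zeta$ be the 3–cycle taking $\{1,2\}$ to $\{1,3\}$. Then $(1+P_{13})v=-\zeta v$. By (1), $\Psi_{13}v\equiv-\frac12\zeta\Psi v$ modulo $\Lambda$–multiples of trees, and similarly for $\Psi_{23}$. Summing gives $2tv\equiv\frac32\Pi'\Psi v$. The $P_{12}$–invariant combinations of trees are the multiples of $L_1$. So, on the $P_{12}$–invariant subspace,
$$\Pi\Psi\equiv\tfrac{2t}3\Pi+\Psi\Pi'-\tfrac{4t}3\Pi'\pmod{\Lambda L_1}.$$
As $\Pi L_1=0$, induction shows that $\Pi$ preserves $\Lambda[\Psi]L_1$.

Let $G$ be the $S_3$–span of $\Lambda[\Psi]L_1$. For $v$ fixed by $P_{12}$, we have $(1+P_{12})P_{13}v=3\Pi v-v$. Thus the $P_{12}$–invariant part of $G$ is $\Lambda[\Psi]L_1$. The space $G$ contains all the $Y_{ij}F_3$. By (1), it is therefore stable under the $\Psi_{ij}$ and contains the $\Psi_{ij}F_4^{\rm alt}$. Corollary 3.2 gives $F_4=G+F_4^{\rm alt}$. ∎

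We also need a finiteness statement. Let $\mathcal J_{n,\ell}$ be the graded algebra over $\mathbb C$ generated by $S_n$ and by elements $\Psi_{ij}=\Psi_{ji}$ of degree one, which $S_n$ permutes by conjugation. The relations, for distinct indices, are
$$[\Psi_{ij},\Psi_{kl}]=0,\qquad[\Psi_{ij},\Psi_{ik}+\Psi_{jk}]=0,\qquad P_{ij}\Psi_{ij}=\Psi_{ij},\qquad\Psi_{ij}^\ell=0.$$

**Lemma 3.4.** *The algebra $\mathcal J_{n,\ell}$ is finite dimensional.*

*Proof.* We show by induction on $n$ that every non-zero module has a non-zero vector killed by all the $\Psi_{ij}$. This is clear for $n=2$. For $n\ge3$, it suffices to find a non-zero vector killed by the $\Psi_{ij}$ for one $i$ and all $j$. Indeed, such vectors form a module over the algebra of the other indices.

We may assume that some $v=\Psi_{12}v_0$ is non-zero. The $\mathcal J_{n-1,\ell}$–module generated by $v$ is spanned by vectors fixed by a transposition, so it contains no sign representation. By induction, it contains a vector $w\ne0$ fixed by $P_{12}$ and killed by the $\Psi_{ij}$ with $i,j<n$.

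Conjugating by $P_{12}$ gives $\Psi_{12}\Psi_{1n}w=\Psi_{12}\Psi_{2n}w$. The sum of these vectors is zero, so both vanish. Moreover,
$$\Psi_{2n}\Psi_{1n}w=P_{1n}\Psi_{12}\Psi_{1n}w=0.$$
So all the $\Psi_{2j}$ kill $\Psi_{1n}w$. If this vector is zero, all the $\Psi_{1j}$ kill $w$. This completes the induction.

Suppose that the algebra is infinite dimensional. Graded left ideals of finite codimension are finitely generated, so there is a maximal graded left ideal of infinite codimension. In the quotient, a homogeneous vector killed by all the $\Psi_{ij}$ generates a non-zero finite dimensional submodule. This contradicts maximality. ∎

## 4 The map $\varphi:R_0\to\Lambda$

In this section, we prove Proposition 2.6.

**Surjectivity.** Let $\Gamma$ be a connected closed diagram with $[\Gamma]$ of positive degree. Choose an edge $a$ that is not a loop. Its neighborhood is a tree with four legs, and we denote its complement by $E$. The tree is a combination of permuted copies of $L_1$.

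If $E$ is connected, Lemma 3.3 writes $[\Gamma]$ as a $\Lambda$–combination of the $[\operatorname{tr}L_n]$ with $n\ge2$. Otherwise, $[\Gamma]$ is zero or a multiple of $t$. By induction on the degree, $\varphi$ is onto.

For $E\in F_4$, we can now write $L_0E=g(\Psi)L_1$ with $g\in R_0[u]$. Omitting $\varphi$, we have
$$[\operatorname{tr}L_nE]=\mu(u^{n+1}g),\qquad[\operatorname{tr}UE]=g(2t).\tag{5}$$

**The kernel is an ideal of $R$.** Since $R=R_0[\sigma_2]$, it suffices to construct a linear map $\Sigma:\Lambda\to R/I$ with $\Sigma\varphi(r)=\sigma_2r$. Here $R/I$ is only known to be an $R_0$–module. We construct $\Sigma$ by induction on the degree $n$, the case $n=0$ being trivial.

By induction, multiplication by $\sigma_3=\omega-2t^3-t\sigma_2$ is defined from $\Lambda_{n-1}$ to $R/I$. Set
$$L'=tL_2-L_3+\sigma_3(L_0-U).$$
If $E$ is connected and $[\operatorname{tr}L_1E]$ has degree $n$, then $[\operatorname{tr}L'E]$ is well defined in $R/I$. By (4) and (5),
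$$[\operatorname{tr}L'E]=\sigma_2\,\mu(u^2g).\tag{6}$$

We have $\Pi L_2=L_2-\frac t3L_1$ and $\Pi\Psi\Pi=\frac{2t}3\Pi$, so $\Pi L_3=t\,\Pi L_2$. Thus $\Pi L'=0$. Since $L'$ has the symmetries of $L_1$, the assignment $L_1\mapsto L'$ extends to an $S_4$–equivariant map $T\mapsto T'$ on trees with four legs.

In $\mathfrak{so}_q$, the operator $\Psi$ has the eigenvalues $\alpha,\beta,\gamma$ on traceless symmetric tensors, and the dimension is $-c(2t)/\sigma_3$. Therefore $T'$ evaluates to $\sigma_2T$ in $\mathfrak{so}_q$.

For $\Gamma$ of degree $n$ and an edge $a$ as above, define $\Sigma_a(\Gamma)$ as follows. If $E$ is connected, replace the tree $T$ around $a$ by $T'$. If $E$ is disconnected, it determines an element $\lambda\in\Lambda_{n-1}$ with $[\Gamma]=t\lambda$, and we set $\Sigma_a(\Gamma)=t\Sigma(\lambda)$. This respects AS, and IHX at $a$.

We will show that $\Sigma_a(\Gamma)$ does not depend on $a$. It then defines a map on $\Lambda_n$. By (6) and Theorem 2.5(1), this map is the required one.

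It suffices to compare the two internal edges of a subtree with five legs. Let $D$ be the complement of this subtree. If $D$ has a component with one leg, both values are zero. If $D$ has components with two and three legs, these are scalar multiples of a strut and a tripod. Then $\Gamma$ is a scalar multiple of a graph with four vertices, which gives an expression $[\Gamma]=t\lambda$. Both values are $t\Sigma(\lambda)$, by (6).

So assume $D\in F_5$. Let $\mathcal T$ be the space of trees with five legs and a marked internal edge, modulo AS, and IHX at the marked edge. As an $S_5$–module,
$$\mathcal T=\operatorname{Ind}_{S_2\times S_3}^{S_5}\big([1,1]\otimes[2,1]\big)=[3,2]\oplus[3,1,1]\oplus[2,2,1]\oplus[2,1,1,1].$$
Unmarked trees form the module $[3,1,1]$. For $Z\in\mathcal T$, let $Z'$ be obtained by applying $T\mapsto T'$ at the marked edge. We must show that $Z'$ pairs to zero with $F_5$ when $Z$ lies in one of the other three summands.

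The elements $Z=\sum_jY_{5j}T$ satisfy $Z'=0$, by sliding the leg $5$. They are the image of a map from $\operatorname{Ind}_{S_4}^{S_5}[2,2]=[3,2]\oplus[2,2,1]$. This map is injective. Indeed, its composite with $Y_{5j}T\mapsto(1-P_{5j})\otimes T$ is given by $\sum_j(1-P_{5j})$, whose Jucys–Murphy eigenvalues on the two summands are $2$ and $6$. Only $[2,1,1,1]$ remains.

This isotypic part of $F_5$ lies in $\sum Y_{ij}F_4$. To see it, let $w$ be a form of this type which kills the $Y_{ij}F_4$ and is alternating in the legs $1,\dots,4$. By (1), $w\Psi_{ij}=0$ for $i,j\le4$. By (2), $w\Psi_{i5}=2wt$ for each $i$, while $\sum_iw\Psi_{i5}=2wt$. So $wt=0$ and the leg $5$ is inert. By Lemma 3.1, $w$ is alternating, hence zero.

We are reduced to pairing $B_{ij}Z'$ with $F_4$. This element is a combination of permuted ladders and pairs of struts, so it has no alternating part. It therefore suffices to treat the $P_{12}$–symmetrizations of its permutations. Each has the form $h(\Psi)L_0+bU$, with $h\in R[u]$ and $b\in R$ of total degree $4$, and evaluates to zero in every $\mathfrak{so}_q$.

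An element of $R$ of degree less than $6$ that vanishes at all these parameters is zero. Hence $h=h_1c$ and $b=\sigma_3h_1(2t)$ for some $h_1\in R[u]$. By (4) and (5), the pairing with $E\in F_4$ is $\mu(ugh_1c)+b\,g(2t)=0$.

**The inclusions.** Theorem 2.5(2) gives $I\subset QR$. Lift the element of Theorem 2.5(3) to $r\in R_0$. It vanishes at the parameters of all simple Lie algebras. So $r=r_1Q/t$, where $r_1\ne0$ has degree $3$ and vanishes at $E_7$ and $E_8$. This forces $r_1$ to be proportional to $\rho$. Hence $\rho Q\in I$. ∎

## 5 Non-negative parameters

In this section, we prove Proposition 2.7. We will use the following result here and in Section 6. An element $x$ of a Lie algebra $\mathfrak L$ over a ring $A$ is *extremal* if $[x,[x,\mathfrak L]]\subset Ax$.

**Theorem 5.1** ([ZK90]; see also [CSUW01]). *A Lie algebra over a commutative $\mathbb Q$–algebra $A$, generated by finitely many extremal elements, is a finitely generated $A$–module.*

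Zelmanov and Kostrikin prove that a Lie algebra generated by finitely many $x$ with $(\operatorname{ad}x)^2=0$ is nilpotent. The statement above follows by filtering by word length.

Suppose that $\bar J$ vanishes at $(\alpha,\beta)$, with $\alpha\ge0$ and $\beta>0$. Evaluation at $(\alpha,\beta,2\alpha+2\beta)$ is then a character of $\Lambda$. We identify elements of $\Lambda$ with their values, so that $t>0$. For connected closed $\Gamma$, set $\tau(\Gamma)=2t[\Gamma]$, and give the circle the value $1$.

Let $\bar F_k$ be the quotient of $F_k\otimes\mathbb C$ by the elements $D$ such that $\tau$ kills the gluing of $D$ to every diagram without closed components. The operators $P,Y,B,\Psi$ pass to these quotients. Set $\chi(u)=(u-2t)c(u)$.

**Lemma 5.2.** *On $\bar F_k$, we have $\chi(\Psi_{ij})=0$ where $P_{ij}=1$, and $\Psi_{ij}^2=t\Psi_{ij}$ where $P_{ij}=-1$. The space $\bar F_k$ is finite dimensional. The eigenvalues of $H_A$ are non-negative, and the $\Psi_{ij}$ with $i,j\in A$ vanish on its generalized kernel.*

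*Proof.* Apply $\chi(\Psi)L_0$ to a connected diagram and close up. If the complement of the inserted element is connected, the value is zero by (4) and (5). Otherwise, either there is a component with one leg, or the two outputs are joined by a diagram with two legs, on which $\Psi=2t$. The value is zero again. The second relation follows from (1).

For alternating $D$, (1) and (2) put $2tD$ in $\sum Y_{ij}F_{k-1}$. By Corollary 3.2, $\bar F_k$ is generated under the $\Psi_{ij}$ by $\sum Y_{ij}\bar F_{k-1}$. Filter it by word length. The associated graded space is a module over $\mathcal J_{k,4}$. Lemma 3.4 and induction on $k$ show that it is finite dimensional.

Finally, $H_A$ commutes with its summands $\Psi_{ij}$, whose eigenvalues are non-negative. Taking traces on a generalized eigenspace of $H_A$ shows that its eigenvalue is non-negative. If it is zero, each $\Psi_{ij}$ is nilpotent there. Since $0$ is at most a simple root of the two relations, $\Psi_{ij}$ is then zero. ∎

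**First case: $\alpha>0$.** Set $h_k=\dim\bar F_k$ and $\delta=\min(\alpha,\beta)$. By (2), the trace of $\Psi_{12}$ on $\bar F_k$ is $2th_k/(k-1)$. By (1), $Y_{12}$ embeds $\bar F_{k-1}$ in the $t$–eigenspace of $\Psi_{12}$. Since $h_3=1$, we get, for $k\geq4$,
$$0<h_{k-1}\le\frac{2h_k}{k-1},\qquad\dim\ker(P_{12}-1)\le\frac{2t\,h_k}{\delta(k-1)}.\tag{7}$$

Consider a simple $S_k$–module with $j$ boxes outside its first column. The sum of all transpositions acts by the sum of the contents, which is at least $-k(k-j-1)/2$. So the subspace fixed by $P_{12}$ has relative dimension at least $j/(2k-2)$.

By (7), the mean of $j$ over $\bar F_k$ is at most $4t/\delta$. Thus the summands with $j\le j_0=\lceil8t/\delta\rceil$ make up at least half of $\bar F_k$. Each of them has dimension at most $k^{j_0}$, and contains a non-zero vector alternating in the first $k-j_0$ legs.

Let $a(i,j)$ be the dimension of the subspace of $\bar F_{i+j}$ alternating in the first $i$ legs. We have shown that $h_k\le2k^{j_0}a(k-j_0,j_0)$.

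If $i>j$, then $H_{\{1,\dots,i\}}$ is invertible by (3) and Lemma 5.2. On the alternating subspace, it factors through $B_{12}$ by (1). So $B_{12}$ is injective there, and $a(i,j)\le a(i-2,j+1)$. For large $k$, we can apply this $j_0+1$ times:
$$h_k\le2k^{j_0}\,h_{k-j_0-1}\le2k^{j_0}\Big(\frac2{k-j_0-1}\Big)^{j_0+1}h_k.$$
This is impossible for large $k$.

**Second case: $\alpha=0$.** Rescale so that $\beta=1$. Then $t=3$ and $\chi(u)=u(u-1)(u-2)(u-6)$. Set $W=-\frac1{12}\chi(\Psi)L_0$, so that $W-L_1$ is a combination of $L_2,L_3,L_4$. By (4), $\mu(\chi)=60$, hence $\tau(\operatorname{tr}W)=-30$.

Let $\tau_2$ be zero on connected closed diagrams, and the product of the values of $\tau$ on diagrams with two components. For any $E$ with four legs and no closed component,
$$\tau(\operatorname{tr}WE)=-60\,\tau_2(\operatorname{tr}L_0E).\tag{8}$$
Indeed, both sides vanish unless $E$ has two components, each joining an input to an output. In that case, both are $-30$ times the product of the two corresponding scalars.

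We now define an invariant symmetric form on the free complex Lie algebra generated by $e_1,f_1,\dots,e_n,f_n$. This amounts to a function $\Phi$ on trees with legs labelled by the generators. Given such a tree, apply for each $i$ the projection onto the generalized kernel of $H_A$, where $A$ is the set of legs labelled $e_i$. Then sum over all ways of gluing the legs $e_i$ bijectively to the legs $f_i$, and apply $\tau$. The gluing carries $H_A$ to the legs $f_i$, so $e_i$ and $f_i$ play the same role.

Each projection is $q(H_A)$ for a polynomial $q$. We choose $q$ equal to $1$ to high order at $0$, and vanishing to high order at all positive numbers that occur below as an eigenvalue or a sum of two eigenvalues.

Let $x$ be a generator. The tree $\langle[x,[x,y]],z\rangle$ is obtained by applying $\Psi$ to the two displayed legs $x$ of $\langle x,y\rangle\sqcup\langle x,z\rangle$. The gluing symmetrizes these legs, so we may replace $\Psi$ by $L_1$. By Lemma 5.2, the projection kills the terms obtained with $L_2,L_3,L_4$ in place of $L_1$, since each is $\Psi$ applied to a connected diagram. So we may replace $\Psi$ by $W$ and use (8).

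The terms with two components are those where neither the gluing nor an edge of $q(H_A)$ joins the two trees. Keeping only these terms replaces $H_A$ by the sum $H'+H''$ of the operators of the two trees. Their eigenvalues are non-negative, so $q(H'+H'')=q(H')q(H'')$. Hence
$$\Phi\langle[x,[x,y]],z\rangle=-60\,\Phi\langle x,y\rangle\,\Phi\langle x,z\rangle.$$

Let $\mathfrak L$ be the quotient by the kernel of the form. In $\mathfrak L$, each generator satisfies $[x,[x,y]]=-60\langle x,y\rangle x$. By Theorem 5.1, $\mathfrak L$ is finite dimensional.

It is also semisimple. If an abelian ideal were not orthogonal to a generator $x$, it would contain $x$. Then $(\operatorname{ad}x)^2=0$, so $x=0$, which is absurd. Thus the orthogonal of an abelian ideal is an ideal containing all the generators.

Each generator is therefore a long root element of one simple factor. In the standard representation of a classical factor, it has rank at most $2$. So a classical factor generated by $l$ of them has a standard representation of dimension at most $2l$. It follows that $\dim\mathfrak L=O(n^2)$.

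On the other hand, consider the elements $[e_i,[e_j,e_l]]$ and $[f_i,[f_j,f_l]]$ for $i<j<l$. Their pairing matrix is diagonal, with entries $\pm(2t)^2$. So $\dim\mathfrak L\ge\binom n3$, which is a contradiction for large $n$. ∎

## 6 Odd diagrams in exceptional algebras

In this section, we prove Theorem 2.8. We write identities between morphisms with generic elements. We adjoin an odd line $\bar{\mathbf 1}$ to our categories; this kills no morphism. A *vector* of $X$ is a morphism $\mathbf 1\to X$.

### 6.1 Extensions and quotients

For an object $X$ of $\mathcal C$, let $\mathcal C/X$ be the idempotent completion of the quotient by the morphisms that factor through some $X\otimes X'$. Suppose that every morphism $g$ killed by a tensor functor $\mathcal C\to\mathcal C'$ satisfies $g\otimes\mathrm{id}_X=0$. Then
$$\operatorname{index}(\mathcal C)\le\operatorname{index}(\mathcal C')+\operatorname{index}(\mathcal C/X).\tag{9}$$

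To *adjoin a vector and a covector* to $X$, we pass to free modules over $\operatorname{Sym}(X^*\oplus X)[1/s]$, where $s$ is the pairing, and complete under idempotents. Rescaling the covector makes the pairing equal to $1$.

A morphism $g$ dies in this extension exactly when $g\otimes\mathrm{id}_{S^nX}=0$ for large $n$. The partial trace of the symmetrizer of $S^{n+1}X$ is $(\dim X+n)/(n+1)$ times that of $S^nX$. If $\dim X\in S$, choose $n_0$ such that $\dim X+n$ is a unit for all $n\ge n_0$. Then (9) holds with $S^{n_0}X$. If $n_0=0$, the extension is faithful.

### 6.2 Cartan powers

Call an exceptional algebra *isotropic* if it is equipped with vectors $e,f$ such that
$$\langle e,f\rangle=1,\qquad[e,[e,z]]=-2\langle e,z\rangle e,\qquad[f,[f,z]]=-2\langle f,z\rangle f.$$
The second condition says that $\Psi(e\otimes e)=-2\,e\otimes e$. In this subsection, $\mathcal C$ is the universal category, and we reduce the theorem to the isotropic case.

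**Lemma 6.1.** *The largest quotient $X_n$ of $\mathfrak g^{\otimes n}$ on which all $P_{ij}=1$ and all $\Psi_{ij}=-2$ exists and is a direct summand.*

*Proof.* The Casimir operator $C=2tn-2\sum_{i<j}\Psi_{ij}$ commutes with all diagrams. Modulo morphisms that factor through lower tensor powers, we have $\Psi(1-P)=0$ and $\kappa(\Psi)L_0=0$. By Lemma 3.4, the $P_{ij}$ and $\Psi_{ij}$ then generate a finite dimensional algebra. By induction on $n$, the operator $C$ is algebraic over $\mathbb C$. Each of its eigenvalues occurs in a simple module over one of these algebras, on some number $k\le n$ of strands.

Choose a real linear form $\ell$ on $\mathbb C$ with $\ell(1)=1$ and $\ell(\beta_0)\ge2$. Apply it to $S$ through the residue field, so that $\ell(t)\ge0$. In a simple module on $k$ strands, the eigenvalues of $\Psi_{ij}$ belong to $\{-2,0,\beta_0\}$. Taking traces gives
$$\ell(C)\le\ell(C_k),\qquad C_k=2tk+2k(k-1).$$
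Equality holds only if $-2$ is the only eigenvalue of the $\Psi_{ij}$.

For $n\ge2$ and $k<n$, we have $\ell(C_k)<\ell(C_n)$. Let $X_n$ be the generalized eigenspace of $C$ for the residue of $C_n$. It has no non-zero morphism to a lower tensor power. By the equality case, $\Psi_{ij}$ and $\Psi_{ij}-\beta$ are invertible on it. So $P_{ij}=1$ and $\Psi_{ij}=-2$ on $X_n$. Conversely, these relations imply $C=C_n$. ∎

**Lemma 6.2.** *For $k\ge1$, the object $X_k$ is a summand of $X_{k+1}\otimes\mathfrak g$, unless $k=1$ and $\beta_0=2$.*

*Proof.* We describe endomorphisms of $X_k\otimes\mathfrak g$ by diagrams with $k$ inputs labelled $e$, $k$ outputs labelled $f$, and one further input and output. Write $s=\langle e,f\rangle$, $h=[e,f]$, $E=\operatorname{ad}e$ and $F=\operatorname{ad}f$. The defining relations of $X_k$ give
$$E^2=-2\,e\otimes e,\qquad 2EFE=2sE+E^2F+FE^2,$$
and the same with $e,f$ exchanged. So every forest is a rational combination of
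$$s^k,\quad s^{k-1}EF,\quad s^{k-1}FE,\quad s^{k-1}e\otimes f,\quad s^{k-1}f\otimes e,\quad s^{k-2}h\otimes h,\tag{10}$$
where the last one is omitted for $k=1$.

Let $\Omega=-\sum_{i\le k}\Psi_{i,k+1}$. Composing an element of (10) with $\Omega$ creates at most one cycle, of length at most $4$. Our relations remove it, with coefficients affine in $\beta$. So $\Omega$ acts on (10) by a matrix whose entries are universal polynomials of degree at most one in $\beta$.

In the eight Lie algebras of the exceptional series, $X_k$ is the $k$–th Cartan power of $\mathfrak g$. The highest weights of $X_k\otimes\mathfrak g$ are obtained by adding to that of $X_k$ highest weights of $\mathfrak g$ for the centralizer of the highest root $\mathfrak{sl}_2$. Their Casimir values show that $\Omega=2k$ on $X_{k+1}$, and that the other eigenvalues are among
$$k-1,\quad-\beta,\quad-t,\quad-k-t,\quad-2k-2t+2.$$
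Let $q$ be the monic polynomial with these five roots. The coordinates of $(\Omega-2k)q(\Omega)$ in (10) have degree at most $6$ in $\beta$. They vanish for the seven algebras other than $A_1$, where the elements (10) are independent. So they vanish identically, and $q(\Omega)$ factors through $X_{k+1}$.

The partial trace of $q(\Omega)$ over the last strand is a scalar $b_k$, and $\beta b_k$ is a polynomial of degree at most $7$ in $\beta$. For the eight Lie algebras, $b_k=q(2k)\dim X_{k+1}/\dim X_k$. By [LM02, Proposition 1.1], with $a=\beta-4$,
$$\dim X_k=\frac{3a+2k+5}{3a+5}\cdot\frac{\binom{k+2a+3}k\binom{k+5a/2+3}k\binom{k+3a+4}k}{\binom{k+a/2+1}k\binom{k+a+1}k}.$$
Interpolation at these eight values gives
$$b_k=6\,(2k+3\beta-6)(2k+3\beta-5)(k+2\beta-4)(2k+5\beta-12)(k+3\beta-7).$$
This is a unit in $S$ unless $k=1$ and $\beta_0=2$. ∎

Let $\mathcal C'$ be the extension of $\mathcal C$ by the commutative algebra $\big(\bigoplus X_k\otimes X_l\big)[1/s]$. In $\mathcal C'$, the algebra $\mathfrak g$ is isotropic. If $g$ dies in $\mathcal C'$, then $g\otimes\mathrm{id}_{X_n}=0$ for large $n$.

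If $\beta_0\ne2$, Lemma 6.2 shows that (9) holds with $X=\mathfrak g$, and the quotient has index at most $1$.

If $\beta_0=2$, then (9) holds with $X=X_2$. Rescaling the form exchanges the roles of $-2$ and $\beta$, so the same applies to the $\beta$–eigenspace of $\Psi$ in $S^2\mathfrak g$. In the quotient by both eigenspaces, $U=dL_0$. The identity $U_{12}U_{23}U_{12}=U_{12}$ then gives $d^3=d$ on $S^3\mathfrak g$. The residue of $d$ is $-2$, so $S^3\mathfrak g=0$ and all odd diagrams vanish.

In both cases, it remains to bound the index of isotropic algebras.

### 6.3 Isotropic algebras of finite rank

Let $\mathfrak g$ be isotropic. Then $e$, $h=[e,f]$ and $f$ form an $\mathfrak{sl}_2$–triple, and $(\operatorname{ad}e)^3=0$. The image of $(\operatorname{ad}e)^2$ is the line of $e$, so
$$\mathfrak g=\mathfrak{sl}_2\oplus(\mathbb C^2\otimes V)\oplus\mathfrak l.$$
Here $\mathfrak l$ is the centralizer of the triple, and we identify $V$ with the weight one part. The bracket gives a non-degenerate skew form on $V$. The trace of $(\operatorname{ad}h)^2$ gives $\dim V=2t-4$.

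**Lemma 6.3.** *The action $\mathfrak l\to\operatorname{End}V$ is split injective.*

*Proof.* For $z\in\mathfrak l$, the tensor $\Psi(z\otimes e)=\operatorname{ad}z\operatorname{ad}e$ depends only on the action of $z$ on $V$. The relation $\mathcal K(z\otimes e)=0$ recovers $p\,(z\otimes e+e\otimes z)$ from it. Since $p$ is a unit, contracting with $f$ recovers $z$. ∎

**Lemma 6.4.** *For fixed $a,b$, the isotropic algebras with $V\cong\mathbf 1^{\oplus a}\oplus\bar{\mathbf 1}^{\oplus b}$ have bounded index.*

*Proof.* By Lemma 6.3, $\mathfrak g$ is a summand of a fixed sum of copies of $\mathbf 1$ and $\bar{\mathbf 1}$. The idempotent and all the structure maps are then matrices satisfying polynomial equations. They come from a universal example over a finitely generated supercommutative $\mathbb C$–algebra, whose nilradical is nilpotent. So it suffices to show that odd diagrams vanish at its complex points. We may thus assume that $\mathfrak g$ is a finite dimensional complex Lie superalgebra, of total dimension at least $3$.

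Suppose that $x,y$ are non-zero and homogeneous, with $\operatorname{ad}x\operatorname{ad}y=0$. Then $\mathcal K=0$ says that their symmetric product, which has rank at most $2$, is a multiple of the inverse form. So it is zero, and $x,y$ span the same odd line.

Apply this to a proper non-zero ideal and its orthogonal. Both would be lines, which contradicts the dimension. So $\mathfrak g$ is simple.

We now use Kac's classification [Kac77]. A superalgebra of Cartan type has a filtration $\mathfrak g=\mathfrak g_{(-1)}\supset\dots\supset\mathfrak g_{(l)}$ whose last term has $l\ge2$ and dimension at least $2$. Any $x,y\in\mathfrak g_{(l)}$ satisfy $\operatorname{ad}x\operatorname{ad}y=0$, so this case is excluded. Thus $\mathfrak g$ is a simple Lie algebra or is basic classical, and Lemma 2.3 applies. ∎

### 6.4 Isotropic algebras of large rank

Set $A=\operatorname{End}(\mathbf 1)$ and $\mathfrak L=\operatorname{Hom}(\mathbf 1,\mathfrak g)$. A *frame* is a finite dimensional complex simple Lie subalgebra $\mathfrak t\subset\mathfrak L$ containing $e$ and $f$.

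The form restricts to a complex multiple of the Killing form of $\mathfrak t$, so $e$ is a long root vector. Since $e^3$ generates an ideal of finite codimension in the enveloping algebra of $\mathfrak t$, we have
$$\mathfrak g=\mathfrak t\oplus\bigoplus_\lambda M_\lambda\otimes W_\lambda.$$
Here $M_\lambda$ runs over the simple $\mathfrak t$–modules on which $h$ has weights at most $1$.

We say that a property holds *locally* if it holds in each member of a family of extensions which together kill no morphism.

**Lemma 6.5.** *Let $\mathfrak t$ be a frame, and let $\mathfrak m\subset\mathfrak L$ be a finite dimensional $\mathfrak t$–module containing $\mathfrak t$, with no trivial summand. Locally, there are a frame $\mathfrak s\supset\mathfrak t$ and a $\mathfrak t$–linear map $\mathfrak m\to\mathfrak s$, equal to the identity on $\mathfrak t$, which preserves $\langle x,y\rangle$ whenever this is a complex number.*

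*Proof.* The $A$–subalgebra generated by $\mathfrak m$ is generated by $e$, $f$ and finitely many vectors $v$ of weight one. It is also generated by $e$, $f$ and the extremal elements $\exp(\operatorname{ad}v)f$, since their components of weight $-1$ are the $[v,f]$. By Theorem 5.1, it is a finitely generated $A$–module. So it has a form $\mathfrak L_0\supset\mathfrak m$ with the same generators, finite over a finitely generated $\mathbb C$–subalgebra $A_0\subset A$ in which the bilinear form takes its values.

The completions of $A_0$ at its maximal ideals $\mathfrak p$ are flat and jointly faithful. Fix $\mathfrak p$, and let $\mathfrak r$ be the solvable radical of $\mathfrak L_0/\mathfrak p\mathfrak L_0$.

Each extremal generator $x$ is conjugate to $e$, so $x\notin\mathfrak r$. Since $[x,[x,z]]=-2\langle x,z\rangle x$, it follows that $x$ is orthogonal to $\mathfrak r$. Thus $\mathfrak r$ lies in the kernel of the form. The quotient $\mathfrak s$ by $\mathfrak r$ is generated by conjugates of the extremal element $e$, so it is simple.

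Apply the Levi–Malcev theorem successively to the algebras $\mathfrak L_0/\mathfrak p^j\mathfrak L_0$. This lifts $\mathfrak s$ to a subalgebra of the completion of $\mathfrak L_0$ containing $\mathfrak t$. After extending scalars to the completion of $A_0$, it is the required frame. ∎

**Proposition 6.6.** *If $V$ contains $29$ mutually orthogonal hyperbolic pairs of vectors, then all odd diagrams vanish in $\mathfrak g$.*

*Proof.* The assertion is local. We proceed in four steps.

*Step 1: there is a frame $\mathfrak{sl}_{11}$.* Lemma 6.5, applied to $\mathfrak{sl}_2$, gives a frame $\mathfrak s$ whose weight one part has dimension at least $58$. So $\mathfrak s$ is classical, with dual Coxeter number at least $31$. If it is not symplectic, it contains a frame $\mathfrak{sl}_{11}$.

If it is symplectic, choose a second long root triple $(e',h',f')$ commuting with the first. The relation $\mathcal K=0$ gives $\operatorname{tr}(\operatorname{ad}x)^4=3\beta\langle x,x\rangle^2$. Hence $\operatorname{tr}\big((\operatorname{ad}h)^2(\operatorname{ad}h')^2\big)=4\beta$, and the $(1,1)$ weight space of $(h,h')$ has dimension $\beta$.

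Its part in $\mathfrak s$ is a line, so its part in $\mathfrak s^\perp$ has dimension $\beta-1$. Adjoining a vector and a covector to the latter is faithful. Lemma 6.5 then gives a larger frame whose $(1,1)$ weight space has dimension at least $2$. This frame is not symplectic.

*Step 2: the decomposition under $\mathfrak{sl}_{11}$.* Write $\Lambda^j=\Lambda^j\mathbb C^{11}$ and
$$\mathfrak g=\mathfrak{sl}_{11}\oplus\mathfrak z\oplus\bigoplus_{j=1}^{10}\Lambda^j\otimes W_j,\qquad W_{11-j}=W_j^*,$$
where $\mathfrak z$ is the centralizer. For $j\le5$, we have $\Lambda^j\otimes\Lambda^j=\bigoplus_{r=0}^jM_r$, where $M_r$ has two columns, of lengths $j+r$ and $j-r$. The flip acts on $M_r$ by $(-1)^r$, and the Casimir values of the $M_r$ are distinct.

By the $\mathbb Z/11$–grading, the diagonal block of $\Psi$ on $(\Lambda^j\otimes W_j)^{\otimes2}$ is $\Psi_{\mathfrak{sl}_{11}}+\Psi_{\mathfrak z}$. Suppose that the bracket vanishes on $M_r\otimes W_j^{\otimes2}$. Then, by (1), the operator $\Psi_{\mathfrak z}$ equals the scalar $-\Psi_{\mathfrak{sl}_{11}}|_{M_r}$ on the part of $W_j^{\otimes2}$ where the flip is $(-1)^{r+1}$. If this happens for two values of $r$ of the same parity, that part is zero.

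The bracket does vanish for $r<j$, since $M_r$ does not occur in $\mathfrak g$. Hence $W_4=W_5=0$, and so $W_6=W_7=0$. The bracket therefore also vanishes for $r=j$ when $j=2,3$. This gives $W_3=0$ and $\Lambda^2W_2=0$.

Partial traces give $(\dim W_2-1)\,\mathrm{id}_{W_2}=0$, so $\dim W_2$ is idempotent. Locally, either $W_2=0$ or $\dim W_2=1$.

*Step 3: the case $W_2=0$.* Set $W=W_1$ and $T=\mathbb C^{11}\oplus W^*$. The scalars form a summand $\mathbf 1$ of $\mathfrak{gl}(T)$. Define $\iota:\mathfrak g\to\mathfrak{gl}(T)/\mathbf 1$ by the identity on $\mathfrak{sl}_{11}$ and on the two off-diagonal blocks, and by the action of $\mathfrak z$ on $W^*$. It is split injective by Lemma 6.3.

Step 2 with $j=1$ and $r=0,1$ gives $\Psi_{\mathfrak z}=-P-\frac1{11}$ on $W\otimes W$. This says that $\iota\otimes\iota$ sends the inverse form of $\mathfrak g$ to the image of the inverse trace form of $\mathfrak{gl}(T)$.

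By construction, $\iota$ preserves brackets with $\mathfrak{sl}_{11}\oplus\mathfrak z$. For off-diagonal $x,y$, we have
$$[x,y]=\sum_a\langle[z_a,x],y\rangle\,z^a,\tag{11}$$
where $\sum z_a\otimes z^a$ is the inverse form of $\mathfrak{sl}_{11}\oplus\mathfrak z$. The same formula holds in $\mathfrak{gl}(T)$. So $\iota$ is a morphism of Lie algebras.

Regard one leg of an odd diagram as an output and the others as inputs. A spanning tree expresses the diagram using only brackets and inverse forms. So $\iota$ carries its value in $\mathfrak g$ to its value in $\mathfrak{gl}(T)$, modulo scalars. The latter is a universal expression in matrix products and traces, polynomial in $\dim T$. It vanishes for all ordinary $\mathfrak{gl}_q$ by Lemma 2.3, hence identically.

*Step 4: the case $\dim W_2=1$.* Adjoining a vector and a covector to $W_2$ is faithful. Lemma 6.5 then gives a frame containing $\mathfrak{sl}_{11}$ and a copy of $\Lambda^2$.

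In the standard representation of a special linear or symplectic algebra, $e$ has rank one. So its restriction to $\mathfrak{sl}_{11}$ would be $\mathbb C^{11}$ or its dual, plus trivial summands. This is not self-dual and produces no $\Lambda^2$. Our frame is therefore orthogonal, and it contains a frame $\mathfrak{so}_{22}$.

Half-spin modules cannot occur in $\mathfrak g$, by Step 2 applied to $\mathfrak{sl}_{11}\subset\mathfrak{so}_{22}$. Thus
$$\mathfrak g=\mathfrak{so}_{22}\oplus\mathfrak z\oplus(\mathbb C^{22}\otimes W),$$
where $W$ carries a non-degenerate symmetric form. Define $\iota:\mathfrak g\to\mathfrak{so}(\mathbb C^{22}\oplus W)$ as before.

The bracket vanishes on $S^2_0\mathbb C^{22}\otimes\Lambda^2W$, where $S^2_0$ is the traceless part. On $\Lambda^2\mathbb C^{22}\otimes S^2W$, it takes values in $\mathfrak{so}_{22}$ and is determined by the invariance of the form. So (1) determines $\Psi_{\mathfrak z}$ on both $\Lambda^2W$ and $S^2W$. The same equations hold in $\mathfrak{so}(\mathbb C^{22}\oplus W)$. Hence $\iota$ preserves inverse forms, and it preserves brackets by (11). We conclude as in Step 3, using the ordinary $\mathfrak{so}_q$. ∎

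### 6.5 End of the proof of Theorem 2.8

First consider isotropic algebras with $V=V_0\oplus V'$, where $V_0$ is a given sum of copies of $\mathbf 1$ and $\bar{\mathbf 1}$, and $S^nV'=0$. We bound their index by induction on $n$. For $n\le1$, this is Lemma 6.4.

Otherwise, adjoin a vector and a covector to $V'\otimes\bar{\mathbf 1}$. In the extension, $V'=\bar{\mathbf 1}\oplus V''$ and $S^{n-1}V''=0$, so the induction applies. In the quotient appearing in (9), both a symmetric power and an exterior power of $V'$ vanish. So a tensor power of $V'$ vanishes, and $V'=0$ by rigidity. Lemma 6.4 applies again.

Now consider isotropic algebras in which $V$ is the orthogonal sum of $i$ hyperbolic planes of vectors and an object $V'$. We bound their index by decreasing induction on $i$. The case $i=29$ is Proposition 6.6. For $i<29$, adjoining a vector and a covector to $V'$ produces one more hyperbolic plane. The quotient in (9) is of the kind just treated.

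The case $i=0$ covers all isotropic algebras. By Section 6.2, this proves the theorem. ∎

## 7 Vanishing of closed diagrams

In this section, we prove Theorem 2.4.

By Proposition 2.7, the homogeneous ideal $\bar J$ is non-zero. Let $G$ be the greatest common divisor of its elements. Since $R/\rho$ is a polynomial ring in two variables, $\bar J$ contains all homogeneous multiples of $G$ of large degree.

Up to scaling and exchanging $\alpha$ and $\beta$, each zero of $G$ has the form $(-2,\beta_0)$ with $|\beta_0|\ge2$. By Proposition 2.7, $\beta_0$ is non-real or at least $2$. Fix such a zero, of multiplicity $m$, and take $S$ as in Section 2.4. The ideals $J$ and $I$ map to zero in $S$. So we have a morphism $\Lambda\to S$, and a map $QR/I\to S$ given by division by $Q$.

Let $\Gamma$ be a connected closed diagram containing an odd diagram $O$. By Lemma 2.3 and Theorem 2.5(2), $t[\Gamma]\in QR/I$. If $\Gamma$ has a vertex outside $O$, then $[\Gamma]\in QR/I$. Indeed, removing this vertex gives a representative of $\pm[\Gamma]$ containing $O$, which also vanishes in $D(2,1;\cdot)$.

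Consider now closed diagrams, possibly disconnected, with a marked odd diagram $O$ and a marked vertex $v$ outside $O$. Define their *weight* in $S$ as a product over their components. A circle contributes $d$. Another component $\Gamma'$ contributes $[\Gamma']$ if it contains $v$, and $2t[\Gamma']\,d$ otherwise. For the component containing $O$, we first divide $[\Gamma']$ or $2t[\Gamma']$ by $Q$.

**Lemma 7.1.** *The weight respects the relations defining exceptional algebras, applied away from $O$ and $v$.*

*Proof.* This is clear for AS, IHX, the circle and the bubble. Consider an occurrence of $\mathcal K$, and let $E$ be the part of the diagram attached to its four legs. If $E$ has a component with one leg, all terms vanish.

Suppose that $E$ has two components with two legs. One of them avoids $v$, and we may replace it by a strut, up to a common factor. Since $\mathcal K$ is symmetric, closing it with a strut gives the factor $\kappa(2t)+pd/2=0$.

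Suppose that $E$ is connected. By (5), the relevant element of $R$ is
$$\mu(ug\kappa)+\tfrac p2\,g(2t).$$
It is divisible by $\rho$. Indeed, modulo $\rho$ we have $c=(u-\gamma)\kappa$, $\sigma_3=p\gamma$ and $2t=3\gamma$. So (4) shows that it vanishes both for $g=1$ and for $g$ divisible by $u-\gamma$.

This settles the case where $O$ is not in $E$. If $O$ is in $E$, each term lies in $QR$, after multiplication by $2t$ when $v\notin E$. Since $\rho$ and $Q$ are coprime, the sum lies in $\rho QR$, and the weight is zero. ∎

Let $r$ be the index given by Theorem 2.8. Let $\Gamma$ be a connected closed diagram containing at least $r+2$ odd diagrams. Mark one of them, and a vertex in a second one. Write $[\Gamma]=\varphi(Qx)$ with $x\in R$ homogeneous. The weight of $\Gamma$ is the image of $x$ in $S$.

The complement of the marked parts contains $r$ odd diagrams, so it is zero in the universal exceptional algebra. By Lemma 7.1, the image of $x$ in $S$ is zero.

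There are finitely many zeros of $G$ up to scaling. Take $N\ge r+2$ for each of them. If $\Gamma$ contains $N$ odd diagrams, then $G$ divides the image of $x$ in $R/\rho$. The degree of $x$ tends to infinity with $N$. So, for $N$ large enough, $x\in J$ and $\Gamma=0$. ∎
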